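\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]

\title{Stochastic acceleration and diffusion limit for a collisionless kinetic equation in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study particles moving according to Newton's law in a smooth stationary random potential with finite range of dependence in space and time, in dimension $d\ge2$. There is no collision operator, no symmetry is assumed, and the coupling is not sent to zero. We prove the stochastic acceleration law predicted in the physics literature: the kinetic energy grows like $t^{2/5}$ and the position like $t$. The scaling limit is an explicit diffusion driven by a squared Bessel process of dimension $2d/5$. This holds at any coupling if the initial velocity has a density and exceeds a fixed threshold, and for every initial velocity if the coupling is below a fixed threshold. We also prove that, for almost every potential, the solution of the Liouville equation converges to the solution of a diffusion equation in position and energy. The proof combines perturbed test functions with the conservation of phase space volume.
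\end{abstract}

\section{Introduction}

A kinetic equation driven by a fast random process has two fast mechanisms: the velocities relax, and the driving process mixes. Br\'ehier and Rakotonirina-Ricquebourg~\cite{BR} showed that the two corresponding limits can be taken at the same time, and that the result is a linear diffusion equation. In their work, as in~\cite{DV12,DV21}, relaxation is caused by a collision operator which is part of the model. Such operators are themselves meant to describe the effect of a random environment~\cite{KP,PV,GR}. The underlying question is therefore whether a diffusion equation follows from the equations of motion alone.

We answer this question for the Liouville equation
\begin{equation}\label{eq:kin}
\partial_t f^{\eps,\delta}+\frac1\eps\,v\cdot\nabla_xf^{\eps,\delta}-\frac1{\eps^2\delta}(\nabla_xV)\Big(\frac t{\eps\delta^2},\frac x{\eps\delta^2}\Big)\cdot\nabla_vf^{\eps,\delta}=0,\qquad f^{\eps,\delta}(0)=f_0,
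\end{equation}
where $x,v\in\R^d$ and $V$ is a stationary random potential. We prove that when $(\eps,\delta)\to(0,0)$ with $\delta\le\eps^2$, the distribution of the position $x$ and of the speed $u=|v|$ converges to the solution of
\begin{equation}\label{eq:lim}
\partial_t\bar f+J\cdot\nabla_x\bar f=u^5\dv_x(K\nabla_x\bar f)+\kappa\,u^{1-d}\partial_u\big(u^{d-4}\partial_u\bar f\big).
\end{equation}
The coefficients $J$, $K$ and $\kappa$ are computed from the covariance of $V$. The parameter $\delta$ is the deflection of a particle over one correlation length, and it governs the creation of a collision operator by the noise. The parameter $\eps$ is the Knudsen number of this operator, and it governs the diffusion approximation.

The characteristics of~\eqref{eq:kin} are rescaled solutions of
\begin{equation}\label{eq:newton}
\dot x=v,\qquad \dot v=-\lambda\nabla_xV(t,x),
\end{equation}
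with $\lambda=\delta/\eps^2$. The regime $\delta=\eps^2$ thus describes a potential of fixed strength, and it is the one which governs the large time behavior of~\eqref{eq:newton}. Determining this behavior is the problem of stochastic acceleration, which goes back to Fermi and Sturrock~\cite{St}. Formal arguments and simulations~\cite{GFZ,Ro,ADLP} predict that, for $d\ge2$,
\begin{equation}\label{eq:law}
|v(t)|^2\approx t^{2/5},\qquad |x(t)|\approx t.
\end{equation}

Most rigorous results concern vanishing coupling. The limit $\delta\to0$ with $\eps$ fixed leads to a Fokker--Planck equation: see~\cite{KP,DGL} for static fields and~\cite{PV,GR} for time dependent ones. Komorowski and Ryzhik~\cite{KR} reached spatial diffusion in a weak static potential, where energy is conserved. At fixed coupling, Dolgopyat and Koralov~\cite{DK} obtained the law $|v|\approx t^{1/3}$ for a static force which is not a gradient, when $d\ge4$ and the initial speed is large. The closest result on~\eqref{eq:law} is due to Soret and De Bi\`evre~\cite{SD}. They replace~\eqref{eq:newton} by a Markov chain of independent collisions, and prove the $t^{2/5}$ law with high probability when $d>5$ and the initial speed is large. To our knowledge, \eqref{eq:law} has not been proved for the dynamics~\eqref{eq:newton} itself.

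Our first main result, Theorem~\ref{thm:acc}, proves~\eqref{eq:law} for potentials with finite range of dependence, in every dimension $d\ge2$. It takes the form of a functional limit theorem for the position and the speed. Our second main result, Theorem~\ref{thm:diff}, is the convergence of~\eqref{eq:kin} to~\eqref{eq:lim}. It holds almost surely when the coupling is fixed.

The proof uses martingale problems and perturbed test functions~\cite{PSV,Ku}, as does~\cite{BR}, and a second order expansion in the manner of~\cite{Kh,KP}. Two difficulties are specific to the present problem. First, the mean energy gain per correlation length is of order $|v|^{-4}$, whereas its fluctuation is of order $|v|^{-1}$. We attain this precision by treating the energy as an additional variable, so that the equations are linear in $V$, and by using a clock adapted to the speed. Second, when $d<5$ the limit process returns to zero speed, and at low speed and fixed coupling no expansion is available. We control this region by combining an excursion estimate with the ergodic theorem for the infinite Liouville measure. The passage from averaged to almost sure convergence uses the two-particle variance argument of~\cite{BS}.

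Section~\ref{sec:setting} contains the assumptions and Section~\ref{sec:results} the results. In Section~\ref{sec:desc} we state three auxiliary propositions and deduce the theorems from them. These propositions are proved in Section~\ref{sec:aux}.

\section{Setting}\label{sec:setting}

\subsection{Notation}

We assume $d\ge2$ and write $z=(t,x)\in\R^{1+d}$. The unit sphere of $\R^d$ is $\Sp$, with normalized average $\langle\cdot\rangle$, gradient $\nabla_\Sp$ and divergence $\dv_\Sp$. For $v\ne0$ we set $u=|v|$ and $e=v/u$, and $P_e$ is the orthogonal projection onto $e^\perp$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ are deterministic. They may depend on the law of $V$, but not on $\lambda\in(0,1]$ or on $\eps$.

\subsection{Assumptions on the driving potential}

\begin{assumption}\label{ass:V}
The random field $V:\R^{1+d}\to\R$ is stationary and smooth. The field and each of its derivatives are bounded by deterministic constants. The restrictions of $V$ to two sets at distance at least $1$ are independent.
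\end{assumption}

A dilation of $(t,x)$ reduces any finite range of dependence to $1$. Adding a constant, we assume that $V\ge0$. The covariance $R(z)=\operatorname{Cov}(V(0),V(z))$ is smooth, even, and zero for $|z|\ge1$. Its Fourier transform $\hat R(\omega,\xi)$ is continuous and nonnegative.

\begin{assumption}\label{ass:R}
One has $\hat R(0)=\int R(z)\,dz\neq0$.
\end{assumption}

Both assumptions are in force from now on. They are stable under multiplication of $V$ by a constant, so the restriction $\lambda\le1$ does not limit the strength of the potential.

\begin{example}
Let $w\in C_c^\infty(\R^{1+d})$ with $\int w\ne0$. After a dilation, the assumptions hold for a gas of scatterers $V=\sum_i\xi_iw(\cdot-z_i)$, where $(z_i)$ is a Mat\'ern hard core process in space-time and the $\xi_i$ are i.i.d., bounded, centered and nonzero. They also hold for $V=w*\operatorname{sign}(G)$, where $G$ is a nonzero centered stationary Gaussian field with smooth, nonnegative and compactly supported covariance.
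\end{example}

\subsection{Effective coefficients}

For $(e,h)\in\Sp\times[0,1]$, define the smooth functions
\[
\mathsf a=-\int_0^\infty P_e\nabla_x^2R(hr,re)P_e\,dr,\quad
\mathsf b=\int_0^\infty P_e\nabla_x\partial_tR(hr,re)\,dr,\quad
\mathsf k=-\int_0^\infty\partial_t^2R(hr,re)\,dr.
\]
The subscripts $0$ and $1$ denote the value and the $h$-derivative at $h=0$. For $\theta\in\R$ and $w\perp e$, Fourier inversion gives
\begin{equation}\label{eq:pos}
\theta^2\mathsf k_0+2\theta\,\mathsf b_0\cdot w+w\cdot\mathsf a_0w=\frac1{2(2\pi)^d}\int_{\R\times e^\perp}(\theta\omega-w\cdot\xi)^2\hat R(\omega,\xi)\,d\omega\,d\xi .
\end{equation}
This form is positive definite by Assumption~\ref{ass:R}. Hence $\mathcal C=\dv_\Sp(\mathsf a_0\nabla_\Sp\,\cdot)$ is elliptic and self-adjoint, and it is invertible on smooth functions of mean zero. Let $\chi:\Sp\to\R$ and $\psi:\Sp\to\R^d$ be the mean zero solutions of
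\begin{equation}\label{eq:cell}
\mathcal C\chi=-\dv_\Sp\mathsf b_0,\qquad\mathcal C\psi=-e,
\end{equation}
and set
\begin{equation}\label{eq:coef}
\kappa=\langle\mathsf k_0+\mathsf b_0\cdot\nabla_\Sp\chi\rangle,\qquad K=\langle e\otimes\psi\rangle,\qquad J=-d\,\langle e\chi\rangle .
\end{equation}
Integration by parts shows that $\kappa$ is the average of~\eqref{eq:pos} at $(\theta,w)=(1,\nabla_\Sp\chi)$, and that $K_{ij}=\langle\nabla_\Sp\psi_i\cdot\mathsf a_0\nabla_\Sp\psi_j\rangle$. Thus $\kappa>0$ and $K$ is symmetric positive definite. If $R$ is radial in $x$, then $\mathsf b_0=0$ and $\mathsf a_0=\alpha P_e$ for a constant $\alpha$. In that case $J=0$, $\kappa=\mathsf k_0$ and $K=I/(d(d-1)\alpha)$.

\section{Main results}\label{sec:results}

\subsection{Description of the model and of the limit problem}

Equation~\eqref{eq:newton} has a global flow which preserves $dx\,dv$. Given $0<\delta\le\eps^2\le1$, set
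\begin{equation}\label{eq:scal}
\lambda=\delta/\eps^2,\qquad\ell=\eps\delta^2=\lambda^2\eps^5 .
\end{equation}
The characteristics of~\eqref{eq:kin} are the curves $(\ell x(t/\ell),\eps v(t/\ell))$, and $f^{\eps,\delta}(t)$ is the image of $f_0$ under their flow.

The limit process $(X,Y)$ takes values in $\R^d\times[0,\infty)$ and solves
\begin{equation}\label{eq:sde}
dX_t=J\,dt+\sqrt{2Y_t}\,K^{1/2}dW_t,\qquad dY_t=5d\kappa\,dt+5\sqrt{2\kappa Y_t}\,dB_t,
\end{equation}
where $W$ and $B$ are independent Brownian motions. Its generator is
\[
\A=J\cdot\nabla_x+y\,K:\nabla_x^2+5d\kappa\,\partial_y+25\kappa\,y\,\partial_y^2 .
\]
The process $2Y/(25\kappa)$ is a squared Bessel process of dimension $2d/5$. Hence~\eqref{eq:sde} has a unique solution, which does not explode~\cite[Chapter XI]{RY}. If the process starts from $(0,0)$, then $Y_t$ has the Gamma law with shape $d/5$ and scale $25\kappa t$, and
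\[
\E\,e^{i\xi\cdot X_t}=e^{it\,\xi\cdot J}\Big(\cosh\big(5t\sqrt{\kappa\,\xi\cdot K\xi}\,\big)\Big)^{-d/5}.
\]

Let now $f_0$ be a probability density on $\R^{2d}$, and let $(X_0,Y_0)$ have the law of $(x,|v|^5)$ under $f_0$. Write the law of $(X_t,Y_t^{1/5})$ as $\bar f(t,x,u)\,u^{d-1}dx\,du$. By It\^o's formula, $\bar f$ is a weak solution of~\eqref{eq:lim} with no flux through $u=0$. This is the solution we refer to below.

\subsection{Convergence results}

\begin{theorem}\label{thm:acc}
There exist $u_*\in(0,\infty)$ and $\lambda_0\in(0,1]$, depending only on the law of $V$, with the following property. Fix $\lambda\in(0,1]$, and let $(x,v)$ solve~\eqref{eq:newton} with an initial state independent of $V$. Assume one of the following conditions.
\begin{enumerate}
\item[(i)] The law of $v(0)$ has a density, and $\sup_{t\ge0}|v(t)|>u_*$ almost surely. The latter holds in particular if $|v(0)|>u_*$.
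\item[(ii)] $\lambda\le\lambda_0$.
\end{enumerate}
Then, when $T\to\infty$,
\[
\Big(\frac{x(Tt)}T,\ \frac{|v(Tt)|^5}{\lambda^2T}\Big)_{t\ge0}\longrightarrow(X_t,Y_t)_{t\ge0}
\]
in distribution in $C([0,\infty),\R^{d+1})$, where $(X,Y)$ solves~\eqref{eq:sde} and starts from $(0,0)$. If in addition $v(0)$ is bounded, then
\[
\E|v(t)|^2\sim\frac{\Gamma((d+2)/5)}{\Gamma(d/5)}\,\big(25\kappa\lambda^2t\big)^{2/5}\qquad(t\to\infty).
\]
\end{theorem}

\begin{theorem}\label{thm:diff}
Let $f_0$ be a probability density on $\R^{2d}$, let $T>0$, and let $g$ be bounded and continuous on $\R^d\times[0,\infty)$. When $(\eps,\delta)\to(0,0)$ with $\delta\le\eps^2$,
\[
\sup_{t\le T}\Big|\iint g(x,|v|)f^{\eps,\delta}(t,x,v)\,dx\,dv-\iint g(x,u)\bar f(t,x,u)\,u^{d-1}dx\,du\Big|\longrightarrow0
\]
in probability. If $\delta=\lambda\eps^2$ with $\lambda\in(0,1]$ fixed, the convergence holds almost surely.
\end{theorem}

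\subsection{Discussion}

At speed $u$, the direction of motion is randomized in a time of order $u^3/\lambda^2$, and the speed changes in a time of order $u^5/\lambda^2$. The ratio of these times is $u^{-2}$. The separation of scales which is imposed in~\eqref{eq:kin} is therefore produced by the dynamics in Theorem~\ref{thm:acc}. The position diffuses with a coefficient of order $u^5/\lambda^2\approx t$, which explains why $|x(t)|\approx t$. The law of $X$ does not depend on the amplitude of the potential. The vector $J$ is an effective velocity of the medium.

The process $Y$ returns to $0$ if and only if $d<5$. This agrees with the restriction on the dimension in~\cite{SD}, and shows that in physical dimensions the return to low energy is part of the problem. The convergence in Theorem~\ref{thm:diff} is weak, as expected: the $L^2$ norm is conserved by~\eqref{eq:kin} and dissipated by~\eqref{eq:lim}.

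Several questions remain open. At strong coupling we do not exclude that some particles stay below the speed $u_*$ forever. Theorem~\ref{thm:acc} is a statement under the joint law of the potential and the initial state. Finally, decorrelation in time is used to rule out recollisions. We therefore do not cover the time periodic scatterers of~\cite{ADLP}, nor do we treat unbounded potentials or the case $d=1$.

\section{Description of the proof}\label{sec:desc}

\subsection{Clock and filtration}\label{sec:clock}

We measure the energy by
\[
p=\big(1+|v|^2+2\lambda V(t,x)\big)^{1/2},\qquad\text{so that}\qquad 1\le p^2-|v|^2\lesssim1,
\]
and we use the clock $s=\int_0^tp\,dt'$, which is close to arc length at high speed. In this clock,
\begin{equation}\label{eq:s}
\frac{dz}{ds}=\mathsf u:=\frac{(1,v)}p,\qquad\frac{dv}{ds}=-\frac\lambda p\nabla_xV(z),\qquad\frac{dp}{ds}=\frac\lambda{p^2}\partial_tV(z).
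\end{equation}
A subscript $s$ denotes the value at clock $s$, and $p(t)$ is the value at time $t$. For an integer $n$, let $\G_n$ be generated by $(z_s,v_s,p_s)_{s\le n}$. During a bounded number of steps, $x$, $v$ and $p$ change by $O(1)$. Moreover,
\begin{equation}\label{eq:step}
t_{n+1}-t_n\le1,\qquad t_{n+1}-t_n\asymp p_n^{-1},\qquad t_{n+1}-t_n=p_n^{-1}\big(1+O(p_n^{-3})\big).
\end{equation}
The stopping time $N(T)=\min\{n:t_n>T\}$ is bounded once the initial state is given, and $\sum_{n<N(T)}p_n^{-1}\lesssim T+1$.

Fix $\bar p\ge2$ such that $p\ge\bar p$ implies $|v|>\max(p/2,\,1,\,4\|\nabla_xV\|_\infty)$, and fix an integer $L\ge4\bar p$.

We shall use the following \emph{locality property}. Tile $\R^{1+d}$ by closed cubes of diameter $1/2$. For a compact set $\Gamma$, let $S(\Gamma)$ be the union of the cubes which meet $\Gamma$, so that $\Gamma$ lies in the interior of $S(\Gamma)$. Let $\Gamma$ be the space-time path of the particle up to a given value of $t$ or of $s$, possibly with one more point determined by the trajectory. If $S(\Gamma)=Q$ for one potential, then any potential which agrees with it on $Q$ produces the same trajectory. Hence the event $\{S(\Gamma)=Q\}$, and the trajectory on this event, depend only on the initial state and on $V|_Q$.

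The estimates in the next two subsections are stated for a deterministic initial state, and their constants do not depend on it.

\subsection{Perturbed test functions}

Define
\[
D(v)=-\int_0^\infty\nabla_x^2R(\tau,\tau v)\,d\tau,\qquad\tilde\nabla=\nabla_v+\frac vp\,\partial_p,\qquad\LL_\lambda F=v\cdot\nabla_xF+\lambda^2\,\tilde\nabla\cdot\big(D\tilde\nabla F\big).
\]
Note that $\tilde\nabla$ is the gradient in $v$ when $p^2-|v|^2$ is held fixed. For a smooth function $F(x,v,p)$ on the convex set $\mathcal D=\{|v|\le p,\ p\ge1\}$, and for $q\ge0$, set
\[
[F]_q=\max_{1\le i+j+k\le3}\ \sup_{\mathcal D}\ p^{-q+\min(1,i+j)}\Big(\frac{p^4}{\lambda^2}\Big)^ip^{j+k}\,\big|\nabla_x^i\nabla_v^j\partial_p^kF\big| .
\]
We write $F_s=F(x_s,v_s,p_s)$. The first auxiliary result shows how the collision operator arises.

\begin{proposition}\label{prop:exp}
For all $n\ge0$,
\[
p_n\,\E\big[F_{n+L+1}-F_{n+L}\,\big|\,\G_n\big]=(\LL_\lambda F)_n+O\big(\lambda^3p_n^{q-6}[F]_q\big),
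\]
with a constant independent of $F$.
\end{proposition}

The second one removes the direction of motion. For a smooth function $\phi(x,p)$ on $\R^d\times[1,\infty)$, set
\begin{gather*}
\|\phi\|_q=\max_{1\le i+k\le5}\ \sup\ p^{-q}\Big(\frac{p^5}{\lambda^2}\Big)^ip^k\,\big|\nabla_x^i\partial_p^k\phi\big|,\\
\A_\lambda\phi=J\cdot\nabla_x\phi+\frac{p^5}{\lambda^2}K:\nabla_x^2\phi+\lambda^2\kappa\,p^{1-d}\partial_p\big(p^{d-4}\partial_p\phi\big).
\end{gather*}

\begin{proposition}\label{prop:ptf}
For every $\phi$ there is a $(\G_n)$-adapted sequence $(\Phi_n)$ such that, for all $q\ge0$ and $n\ge0$,
\begin{align}
|\Phi_n-\phi(x_n,p_n)|&\lesssim p_n^{q-1}\|\phi\|_q,\label{eq:ptf1}\\
\big|p_n\,\E[\Phi_{n+1}-\Phi_n\,|\,\G_n]-\A_\lambda\phi(x_n,p_n)\big|&\lesssim\lambda^2p_n^{q-6}\|\phi\|_q,\label{eq:ptf2}
\end{align}
with constants depending on $q$ but not on $\phi$.
\end{proposition}

\subsection{Time spent at low energy}

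The error in~\eqref{eq:ptf2} is small compared with the main term only when $p_n$ is large. The next two results control the remaining times.

\begin{proposition}\label{prop:low}
There exist $p_*$ and $\lambda_0\in(0,1]$, depending only on the law of $V$, such that for every $\lambda\in(0,1]$, every initial state and every $\Lambda<\infty$,
\begin{equation}\label{eq:low1}
\frac1T\int_0^T\PP\big(p_*\le p(t)\le\Lambda\big)\,dt\xrightarrow[T\to\infty]{}0 .
\end{equation}
If $\lambda\le\lambda_0$, then moreover
\begin{equation}\label{eq:low2}
\frac1T\int_0^T\PP\big(p(t)\le\Lambda\big)\,dt\xrightarrow[T\to\infty]{}0 .
\end{equation}
\end{proposition}

Let $\tau_zV=V(z+\cdot)$. For the solution of~\eqref{eq:newton} with $x(0)=0$, define $\mathcal T_t(V,v(0))=(\tau_{(t,x(t))}V,v(t))$. This is a flow on the set of pairs $(V,v)$.

\begin{lemma}\label{lem:inv}
The flow $\mathcal T_t$ preserves the $\sigma$-finite measure $\mu=\PP\otimes dv$.
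\end{lemma}

\begin{proof}
Let $g\ge0$, and let $\varrho$ be a probability density on $\R^d$. By stationarity,
\[
\int g\circ\mathcal T_t\,d\mu=\E\iint\varrho(x(0))\,g\big(\tau_{(t,x(t))}V,v(t)\big)\,dx(0)\,dv(0).
\]
Change variables to $(x,v)=(x(t),v(t))$, with Jacobian $1$. The displacement $x(0)-x$ is a function $\xi$ of $(\tau_{(t,x)}V,v)$. By stationarity again, the integral equals $\int g\,\big(\int\varrho(x+\xi)\,dx\big)\,d\mu=\int g\,d\mu$.
\end{proof}

\subsection{Martingale property}

Let $\eps\to0$, let $\lambda\in(0,1]$ depend on $\eps$ in an arbitrary way, and let $\ell$ be given by~\eqref{eq:scal}. Set
\[
Z^\eps_t=\big(\ell\,x(t/\ell),\ \eps^5p(t/\ell)^5\big).
\]
The initial state is independent of $V$ and may depend on $\eps$. Since $p-|v|=O(1)$, replacing $p$ by $|v|$ in $Z^\eps$ does not affect its limit.

\begin{proposition}\label{prop:conv}
Assume that $Z_0^\eps$ converges in distribution, and that for all $T,\Lambda<\infty$,
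\begin{equation}\label{eq:occ}
\int_0^T\PP\big(p(t/\ell)\le\Lambda\big)\,dt\xrightarrow[\eps\to0]{}0 .
\end{equation}
Then $Z^\eps$ converges in distribution in $C([0,\infty),\R^{d+1})$ to the solution of~\eqref{eq:sde} with the limit initial law.
\end{proposition}

\begin{proof}
Fix $\varphi\in C_c^\infty(\R^{d+1})$; constants in this proof may depend on $\varphi$. Let $\phi(x,p)=\varphi(\ell x,\eps^5p^5)$. Then $\A_\lambda\phi=\ell\,(\A\varphi)(\ell x,\eps^5p^5)$. Since $\eps p\lesssim1$ on the support of $\phi$, we have both $\|\phi\|_5\lesssim\eps^5$ and $\|\phi\|_1\lesssim\eps$.

By~\eqref{eq:s}, the quantities $\varphi(Z^\eps)$ and $\A\varphi(Z^\eps)$ vary by $O(\eps)$ during one step. Proposition~\ref{prop:ptf} and~\eqref{eq:step} give $\Phi_n=\phi(x_n,p_n)+O(\eps)$ and
\[
\E[\Phi_{n+1}-\Phi_n\,|\,\G_n]=\int_{\ell t_n}^{\ell t_{n+1}}\Big(\A\varphi(Z^\eps_t)+O\big(\eps+p(t/\ell)^{-1}\big)\Big)dt .
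\]
By optional stopping,
\[
M^\eps_t=\Phi_{N(t/\ell)}-\sum_{n<N(t/\ell)}\E[\Phi_{n+1}-\Phi_n\,|\,\G_n]
\]
is a martingale for the filtration $(\G_{N(t/\ell)})_{t\ge0}$, to which $Z^\eps$ is adapted. It is bounded on bounded time intervals, uniformly in $\eps$. Using $p^{-1}\le\Lambda^{-1}+\ind_{p\le\Lambda}$ and~\eqref{eq:occ}, we obtain
\begin{equation}\label{eq:mart}
\E\sup_{t\le T}\Big|\varphi(Z^\eps_t)-\int_0^t\A\varphi(Z^\eps_r)\,dr-M^\eps_t\Big|\xrightarrow[\eps\to0]{}0 .
\end{equation}

Let $\sigma\le\sigma'\le\min(\sigma+h,T)$ be stopping times. Applying~\eqref{eq:mart} to $\varphi$ and to $\varphi^2$ gives
\[
\E\big|\varphi(Z^\eps_{\sigma'})-\varphi(Z^\eps_\sigma)\big|^2=\E\big[\varphi^2(Z^\eps_{\sigma'})-\varphi^2(Z^\eps_\sigma)\big]-2\,\E\big[\varphi(Z^\eps_\sigma)\big(\varphi(Z^\eps_{\sigma'})-\varphi(Z^\eps_\sigma)\big)\big]\lesssim h+o(1).
\]
By Aldous's criterion, the continuous processes $\varphi(Z^\eps)$ are tight. Hence $Z^\eps$ is tight as a continuous process in the one point compactification of $\R^d\times[0,\infty)$; see~\cite[Theorem 3.9.1]{EK}. By~\eqref{eq:mart}, every limit point solves the martingale problem for $\A$. It is therefore a weak solution of~\eqref{eq:sde} until it reaches the point at infinity. Since~\eqref{eq:sde} has a unique solution and this solution does not explode, the result follows.
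\end{proof}

\subsection{Proofs of Theorems~\ref{thm:acc} and~\ref{thm:diff}}

\begin{proof}[Proof of Theorem~\ref{thm:acc}]
We take $u_*=p_*$ and apply Proposition~\ref{prop:conv} with $\eps=(\lambda^2T)^{-1/5}$, so that $\ell=1/T$ and $Z_0^\eps\to0$. Condition~\eqref{eq:occ} follows from~\eqref{eq:low2}. In case (ii), \eqref{eq:low2} is given by Proposition~\ref{prop:low}, after conditioning on the initial state. Let us prove it in case (i). By stationarity we may assume $x(0)=0$. The law of $(V,v(0))$ is then absolutely continuous with respect to $\mu$.

We use Birkhoff's theorem for a flow preserving a $\sigma$-finite measure. For $g\in L^1(\mu)$, the averages $T^{-1}\int_0^Tg\circ\mathcal T_t\,dt$ converge almost everywhere to an invariant function $\bar g\in L^1(\mu)$. Moreover, $\int_B\bar g\,d\mu=\int_Bg\,d\mu$ for every invariant set $B$ of finite measure.

Regard $p$ as the function $(1+|v|^2+2\lambda V(0))^{1/2}$ of $(V,v)$. Then $g=\ind_{p\le\Lambda}$ is integrable, and for $\eta>0$ the set $B=\{\bar g>\eta\}$ is invariant and has finite measure. By~\eqref{eq:low1}, the Birkhoff limit of $\ind_{p_*\le p\le\Lambda'}$ vanishes almost everywhere, for every $\Lambda'$. Integrating it over $B$ shows that $p<p_*$ almost everywhere on $B$. Since $B$ is invariant and $t\mapsto p(t)$ is continuous, it follows that $\sup_tp(t)\le p_*$ almost everywhere on $B$. But $|v|\le p$, so under (i) the pair $(V,v(0))$ lies in $B$ with probability zero. As $\eta$ is arbitrary, $\bar g=0$ almost surely, and~\eqref{eq:low2} follows by dominated convergence.

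Finally, assume that $v(0)$ is bounded, and apply Proposition~\ref{prop:ptf} with $\phi=p^5$ and $q=5$. Then $\Phi_n=p_n^5+O(p_n^4)$ and $\E[\Phi_{n+1}-\Phi_n|\G_n]\lesssim p_n^{-1}$. Stopping at $N(t)$ gives $\E\,p(t)^5\le C(1+t)$. Thus $t^{-2/5}|v(t)|^2$ is uniformly integrable for $t\ge1$, and its mean converges to $\E(\lambda^2Y_1)^{2/5}$. This is the stated constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Both evolutions are linear and contract the $L^1$ norm, so we may assume that $f_0$ is bounded and compactly supported. Let $(\ell x(0),\eps v(0))$ have density $f_0$. Let $\mathsf Q^\eps$ be the conditional law of $Z^\eps$ given $V$, and let $\mathsf Q$ be the law of $(X,Y)$. It suffices to show that $\mathsf Q^\eps\to\mathsf Q$ weakly, in probability or almost surely. Indeed, weak convergence on path space implies locally uniform convergence of the time marginals. Constants below may depend on $f_0$, $T$ and $\Lambda$.

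\emph{Convergence of the mean.} The density of $v(0)$ is $O(\eps^d)$. By stationarity and Lemma~\ref{lem:inv}, so is the density of $v(t)$, for every $t$. Hence $\PP(p(t)\le\Lambda)\lesssim\eps^d$, and Proposition~\ref{prop:conv} gives $\E\,\mathsf Q^\eps\to\mathsf Q$.

\emph{Variance.} Let $\Psi$ be a continuous functional of the path on $[0,T]$, with $0\le\Psi\le1$, which vanishes unless $\sup_{t\le T}Y_t\le\Lambda^5$. Put two particles with independent initial states in the same potential. Let $\Gamma^1,\Gamma^2$ be their space-time paths up to time $T/\ell$, and let $\Psi^1,\Psi^2$ be the corresponding values of $\Psi$.

If $Q,Q'$ are finite unions of cubes at distance at least $1$, the locality property shows that $\Psi^1\ind_{S(\Gamma^1)=Q}$ and $\Psi^2\ind_{S(\Gamma^2)=Q'}$ are independent. Summing over such pairs gives
\[
\operatorname{Var}\big(\mathsf Q^\eps(\Psi)\big)=\E[\Psi^1\Psi^2]-\E[\Psi^1]\,\E[\Psi^2]\le\E\big[\Psi^1\Psi^2\,\ind_{\dist(\Gamma^1,\Gamma^2)<2}\big].
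\]
On the event $\Psi^1\Psi^2\ne0$, both speeds stay below $\Lambda/\eps$. Fix $V$ and the first particle. The $2$-neighborhood of $\Gamma^1$ is covered by $O(1/(\eps\ell))$ space-time balls of radius $3$. If the second particle enters one of them at speed at most $\Lambda/\eps$, then it spends a time $\gtrsim\eps$ in the concentric ball of radius $4$, at speed at most $2\Lambda/\eps$. By Liouville's theorem, its phase space density is at most $\|f_0\|_\infty(\ell\eps)^d$ at all times. The expected time spent in this way is therefore $O(\ell^d)$, and each ball is entered at such a speed with probability $O(\ell^d/\eps)$. Since $\ell\le\eps^5$ and $d\ge2$,
\begin{equation}\label{eq:var}
\operatorname{Var}\big(\mathsf Q^\eps(\Psi)\big)\lesssim\ell^{d-1}\eps^{-2}\le\eps^3 .
\end{equation}

\emph{Conclusion.} Countably many functionals of this type determine weak convergence to $\mathsf Q$. Thus $\mathsf Q^\eps\to\mathsf Q$ in probability. If $\lambda$ is fixed, \eqref{eq:var} and the Borel--Cantelli lemma give almost sure convergence along $\eps_j=1/j$.

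For $\eps\in[\eps_{j+1},\eps_j]$, the initial laws of $(x(0),v(0))$ associated with $\eps$ and with $\eps_j$ differ by $o(1)$ in total variation, because dilations act continuously on $L^1$. Moreover, for a given trajectory, $Z^\eps$ is obtained from $Z^{\eps_j}$ by dilations of time and of the two components, with ratios tending to $1$. Almost sure convergence therefore extends to all $\eps\to0$.
\end{proof}

\section{Proof of the auxiliary results}\label{sec:aux}

\subsection{The potential ahead of the particle}

Fix $n$. Let $\Gamma_n=\{z_s:s\le n\}$, and let $\bar z_\sigma=z_n+\sigma\mathsf u_n$ be the free continuation of the trajectory.

\begin{lemma}\label{lem:fresh}
Let $r\ge L$ and $\sigma\ge0$, and let $V'$ and $V''$ be partial derivatives of $V$ of order at least one. Then $\E[V''(\bar z_r)\,|\,\G_n]=0$, and
\[
\E\big[V'(\bar z_\sigma)V''(\bar z_r)\,\big|\,\G_n\big]=c(\bar z_r-\bar z_\sigma),\qquad\text{where }c(z)=\E[V'(0)V''(z)].
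\]
\end{lemma}

\begin{proof}
We first show that $\dist(\bar z_r,\Gamma_n)\ge4$. If $p_n\le\bar p$, the time coordinate of $\bar z_r$ exceeds $t_n$ by $r/p_n\ge4$. If $p_n>\bar p$, only the points of $\Gamma_n$ with time $t\in[t_n-4,t_n]$ need to be considered. For these, $|v(t)-v_n|<|v_n|$, so that $(x(t)-x_n)\cdot e_n\le0$. On the other hand, the position of $\bar z_r$ is ahead of $x_n$ in the direction $e_n$ by $r|v_n|/p_n\ge L/2\ge4$.

By the locality property and Assumption~\ref{ass:V}, conditionally on $\G_n$ the potential at distance more than $1$ from $S(\Gamma_n)$ has its original law. Derivatives of $V$ are centered by stationarity. This proves the first identity. It also proves the second one when $|\bar z_r-\bar z_\sigma|\le2$, since both points are then at distance at least $2$ from $\Gamma_n$.

When $|\bar z_r-\bar z_\sigma|>2$, apply the same argument to $\Gamma=\Gamma_n\cup\{\bar z_\sigma\}$. On $\{S(\Gamma)=Q\}$, the trajectory and $V'(\bar z_\sigma)$ are functions of $V|_Q$, while $\bar z_r$ is at distance more than $1$ from $Q$. Hence the conditional expectation is zero, and so is $c(\bar z_r-\bar z_\sigma)$.
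\end{proof}

\subsection{The second order expansion}

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
Write $y=(v,p)$. Introduce the vector of derivations $\mathsf d=(p^{-1}\partial_p,-\nabla_v)$, indexed like the coordinates $(t,x)$ of $z$, and the vector field in the variable $y$
\[
\X(z)=\frac\lambda p\,\nabla_zV(z)\cdot\mathsf d .
\]
Then~\eqref{eq:s} reads $dz/ds=\mathsf u(y)$ and $dy/ds=\X(z)y$, and
\begin{equation}\label{eq:dF}
\frac{dF}{ds}=\frac vp\cdot\nabla_xF+\X(z)F .
\end{equation}
Fix $r\in[L,L+1]$. In the estimates below, $p$ stands for $p_n$, and we set $\eta=\lambda/p^2$ and $A=p^q[F]_q$.

For $0\le\sigma\le L+1$ we have $p_{n+\sigma}\asymp p$ and $|y_{n+\sigma}-y_n|\lesssim p\eta$. Since $|\nabla_y^k\mathsf u|\lesssim p^{-k}$, we also have $|z_{n+\sigma}-\bar z_\sigma|\lesssim\eta$. Inserting these bounds into the equations gives
\begin{equation}\label{eq:traj}
\begin{aligned}
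y_{n+r}-y_n&=\int_0^r\X(\bar z_\sigma)y\,d\sigma+O(p\eta^2),\\
z_{n+r}-\bar z_r&=\int_0^r(r-\sigma)\,\X(\bar z_\sigma)\mathsf u\,d\sigma+O(\eta^2),
\end{aligned}
\end{equation}
where the integrands are evaluated at $y_n$.

By the definition of $[F]_q$, we have $|\nabla_xF|\lesssim\eta^2A/p$ and $|\mathsf dF|\lesssim A/p^2$. In these bounds each further derivative in $y$ gains a factor $p^{-1}$, and each further derivative in $x$ gains a factor $\eta^2$. Therefore the first term in~\eqref{eq:dF} changes by $O(\eta^3A/p)$ between $n$ and $n+r$. In the second term, replacing the argument $x_{n+r}$ of $F$ by $x_n$ also costs $O(\eta^3A/p)$.

The function $g(z,y)=\X(z)F(x_n,y)$ satisfies $|\nabla_z^i\nabla_y^kg|\lesssim\eta Ap^{-1-k}$ for $i+k\le2$. Taylor's formula and~\eqref{eq:traj} yield
\[
g(z_{n+r},y_{n+r})=g(\bar z_r,y_n)+\int_0^r\X(\bar z_\sigma)\Big[g\big(\bar z_\sigma+(r-\sigma)\mathsf u(y),\,y\big)\Big]_{y=y_n}d\sigma+O(\eta^3A/p),
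\]
where $\bar z_\sigma$ is held fixed in the differentiation.

We now condition on $\G_n$ and use Lemma~\ref{lem:fresh}. The first term has mean zero. The integrand is a combination, with $\G_n$-measurable coefficients, of products of a derivative of $V$ at $\bar z_\sigma$ and a derivative of $V$ at $\bar z_r$. Since $\E[\nabla_zV(0)\otimes\nabla_zV(z)]=-\nabla_z^2R(z)$, its conditional mean is
\[
-\frac\lambda p\,\mathsf d\cdot\Big(\nabla_z^2R\big((r-\sigma)\mathsf u(y)\big)\,\frac\lambda p\,\mathsf dF\Big).
\]
We have $r|\mathsf u_n|\ge4$ and $R=0$ outside the unit ball, so the integral over $r-\sigma$ may be extended to $(0,\infty)$. The substitution $r-\sigma=p\tau$, performed inside the derivative, turns it into
\[
\frac{\lambda^2}p\,\mathsf d\cdot\big(\mathsf D(v)\,\mathsf dF\big),\qquad\mathsf D(v)=-\int_0^\infty\nabla_z^2R(\tau,\tau v)\,d\tau .
\]
The matrix $\mathsf D$ is symmetric, and $\mathsf D(v)(1,v)^{\mathsf T}=\nabla_zR(0)=0$. Its blocks are therefore
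\begin{equation}\label{eq:blocks}
\mathsf D_{xx}=D,\qquad\mathsf D_{xt}=-Dv,\qquad\mathsf D_{tt}=v\cdot Dv .
\end{equation}
It follows that $\mathsf D\,\mathsf dF=(v\cdot D\tilde\nabla F,\,-D\tilde\nabla F)$, and that $\mathsf d\cdot(\mathsf D\,\mathsf dF)=\tilde\nabla\cdot(D\tilde\nabla F)$.

We have shown that the conditional mean of $dF/ds$ at $s=n+r$ equals $p^{-1}(\LL_\lambda F)_n+O(\eta^3A/p)$. It remains to integrate over $r\in[L,L+1]$ and to note that $\eta^3A=\lambda^3p^{q-6}[F]_q$.
\end{proof}

\subsection{Construction of the correctors}

\begin{proof}[Proof of Proposition~\ref{prop:ptf}]
Let $A=p^q\|\phi\|_q$. In the bounds on $\phi$, each $\partial_p$ gains a factor $p^{-1}$ and each $\nabla_x$ gains a factor $\lambda^2p^{-5}$.

\emph{Definition of the correctors.} Define functions of $(x,p,e)$ by
\begin{align*}
F^{(1)}&=\chi(e)\,\partial_p\phi+\lambda^{-2}p^4\,\psi(e)\cdot\nabla_x\phi,\\
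\mathcal R&=p\,e\cdot\nabla_xF^{(1)}+\lambda^2p^{1-d}\partial_p\Big(p^{d-4}\big(\mathsf b_0\cdot\nabla_\Sp F^{(1)}+\mathsf k_0\,\partial_p\phi\big)\Big)\\
&\quad+\lambda^2p^{-3}\dv_\Sp\Big(\mathsf b_0\,\partial_pF^{(1)}+p^{-1}\mathsf a_1\nabla_\Sp F^{(1)}+p^{-1}\mathsf b_1\,\partial_p\phi\Big),\\
F^{(2)}&=-\lambda^{-2}p^3\,\mathcal C^{-1}\big(\mathcal R-\langle\mathcal R\rangle\big).
\end{align*}
Each is a finite sum of terms of the form: a smooth function of $e$, times powers of $p$ and $\lambda$, times a derivative of $\phi$ of order $1$ or $2$. Hence
\[
F^{(1)}=O(A/p),\qquad\mathcal R=O(\lambda^2A/p^5),\qquad F^{(2)}=O(A/p^2).
\]
Their derivatives up to order $3$ obey the same rule as those of $\phi$, and derivatives in $e$ do not change these orders.

Let $\vartheta$ be smooth, equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,1]$. Set
\[
F=\phi+\vartheta(|v|/p)\big(F^{(1)}+F^{(2)}\big),\qquad\Phi_n=\E[F_{n+L}\,|\,\G_n].
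\]
Then $[F]_q\lesssim\|\phi\|_q$ and $|F-\phi|\lesssim A/p$. By~\eqref{eq:s}, $\phi$ changes by $O(A/p^3)$ during $L$ steps. This proves~\eqref{eq:ptf1}. Moreover,
\[
\E[\Phi_{n+1}-\Phi_n\,|\,\G_n]=\E[F_{n+L+1}-F_{n+L}\,|\,\G_n].
\]
By Proposition~\ref{prop:exp}, the estimate~\eqref{eq:ptf2} follows once we show that, at every state of the particle,
\begin{equation}\label{eq:goal}
\LL_\lambda F=\A_\lambda\phi+O(\lambda^2A/p^6).
\end{equation}
If $p\le\bar p$, both $\LL_\lambda F$ and $\A_\lambda\phi$ are $O(\lambda^2A)$, and there is nothing to prove. Assume $p>\bar p$. Near such a state, $\vartheta=1$ and $F$ is a function of $(x,p,e)$.

\emph{The generator in polar coordinates.} By~\eqref{eq:blocks} and the substitution $r=\tau u$,
\[
P_eDP_e=u^{-1}\mathsf a,\qquad P_eDe=u^{-2}\mathsf b,\qquad e\cdot De=u^{-3}\mathsf k,
\]
with $\mathsf a,\mathsf b,\mathsf k$ evaluated at $(e,1/u)$. Let $\partial_u$ be the radial derivative at fixed $p^2-u^2$; it acts on $F$ as $(u/p)\partial_p$. Then
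\begin{equation}\label{eq:polar}
\begin{aligned}
\LL_\lambda F=u\,e\cdot\nabla_xF&+\lambda^2u^{-3}\dv_\Sp\big(\mathsf a\nabla_\Sp F+\mathsf b\,\partial_uF\big)\\
&+\lambda^2u^{1-d}\partial_u\Big(u^{d-4}\big(\mathsf b\cdot\nabla_\Sp F+\mathsf k\,\partial_uF\big)\Big).
\end{aligned}
\end{equation}
Since $\nabla_\Sp F$ and $\partial_pF$ are $O(A/p)$, every term in~\eqref{eq:polar} is $O(\lambda^2A/p^4)$. Also $u/p=1+O(p^{-2})$ and $\partial_u(u/p)=O(p^{-3})$. We may therefore replace $u$ by $p$ throughout~\eqref{eq:polar}, with an error $O(\lambda^2A/p^6)$.

Now expand $\mathsf a,\mathsf b,\mathsf k$ in powers of $1/p$. The terms of order $\lambda^2A/p^4$ are
\[
p\,e\cdot\nabla_x\phi+\lambda^2p^{-3}\big(\mathcal CF^{(1)}+\partial_p\phi\,\dv_\Sp\mathsf b_0\big),
\]
and their sum vanishes by~\eqref{eq:cell}. The terms of order $\lambda^2A/p^5$ are
\[
\mathcal R+\lambda^2p^{-3}\mathcal CF^{(2)}=\langle\mathcal R\rangle .
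\]
All other terms are $O(\lambda^2A/p^6)$.

\emph{The averaged operator.} The last line in the definition of $\mathcal R$ has mean zero. By~\eqref{eq:cell} and the symmetry of $\mathcal C$, for each $i$,
\[
\langle\mathsf b_0\cdot\nabla_\Sp\psi_i\rangle=\langle\psi_i\,\mathcal C\chi\rangle=-\langle e_i\chi\rangle=J_i/d .
\]
Using~\eqref{eq:coef}, we obtain
\begin{align*}
\langle\mathcal R\rangle={}&-\frac pd\,J\cdot\nabla_x\partial_p\phi+\frac{p^5}{\lambda^2}K:\nabla_x^2\phi\\
&+\lambda^2\kappa\,p^{1-d}\partial_p\big(p^{d-4}\partial_p\phi\big)+\frac1d\,p^{1-d}\partial_p\big(p^d\,J\cdot\nabla_x\phi\big).
\end{align*}
The mixed derivatives cancel, so $\langle\mathcal R\rangle=\A_\lambda\phi$. This proves~\eqref{eq:goal}.
\end{proof}

\subsection{Excursions to high energy}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
Let $\zeta$ be smooth and nondecreasing, with $\zeta(r)=r^4$ on $[0,1]$ and $\zeta$ constant on $[2,\infty)$. For $\Lambda\ge1$, let $\phi(p)=\Lambda^4\zeta(p/\Lambda)$. Then $\|\phi\|_4\lesssim1$ and $\|\phi\|_1\lesssim\Lambda^3$. Moreover, $\A_\lambda\phi=4(d-1)\kappa\lambda^2/p$ for $p\le\Lambda$, and $|\A_\lambda\phi|\lesssim\lambda^2/\Lambda$ for $p\ge\Lambda$. By Proposition~\ref{prop:ptf}, there are positive constants $c$, $C$ and $\bar p_1\ge1$, independent of $\lambda$ and $\Lambda$, such that
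\begin{gather}
|\Phi_n-\phi(p_n)|\le C\min(p_n,\Lambda)^3,\label{eq:ly1}\\
\E[\Phi_{n+1}-\Phi_n\,|\,\G_n]\ge\frac{\lambda^2}{p_n}\Big(\frac c{p_n}\ind_{p_n\le\Lambda}-\frac C\Lambda\Big)\qquad\text{if }p_n\ge\bar p_1 .\label{eq:ly2}
\end{gather}
Choose $\bar p_2>\bar p_1$ such that $r^4-Cr^3\ge\bar p_1^4+C\bar p_1^3+1$ for all $r\ge\bar p_2$, and take $\Lambda\ge\bar p_2$.

An \emph{excursion} starts at a step $n$ with $p_n\ge\bar p_2$, if none is in progress, and ends at the first later step $n'$ with $p_{n'}<\bar p_1$. Let $\mathcal E$ be the union of the intervals $[n,n')$. The event $\{n\in\mathcal E\}$ belongs to $\G_n$, and $\mathcal E$ does not depend on $\Lambda$. Let $N=N(T)$, and let $\nu_T$ be the number of excursions which end by step $N$.

By~\eqref{eq:ly1} and the choice of $\bar p_2$, the sequence $\Phi$ decreases by at least $1$ over each completed excursion. Over the unfinished one, if any, it increases by $O(\Lambda^4)$ at most. Summing~\eqref{eq:ly2} over $n\in\mathcal E$, $n<N$, and taking expectations, we obtain
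\[
\E\,\nu_T+c\lambda^2\,\E\sum_{n<N,\ n\in\mathcal E}p_n^{-2}\,\ind_{p_n\le\Lambda}\lesssim\Lambda^4+\frac{T+1}\Lambda .
\]
Divide by $T$, let $T\to\infty$, and then let $\Lambda\to\infty$. For every fixed $\Lambda'$, this gives
\begin{equation}\label{eq:exc}
\E\,\nu_T=o(T),\qquad\E\,\#\{n<N:\ n\in\mathcal E,\ p_n\le\Lambda'\}=o(T).
\end{equation}
Every step with $p_n\ge\bar p_2$ belongs to $\mathcal E$. A step lasts at most one unit of time, and $p$ changes by at most $\|\partial_tV\|_\infty$ during a step. Hence~\eqref{eq:low1} holds with $p_*=\bar p_2+\|\partial_tV\|_\infty$.

To prove~\eqref{eq:low2}, it remains to count the steps outside $\mathcal E$, all of which satisfy $p_n<\bar p_2$. By Assumption~\ref{ass:R},
\[
D_{11}(v)=\frac1{2(2\pi)^d}\int_{\R^d}\xi_1^2\,\hat R(-v\cdot\xi,\xi)\,d\xi>0\qquad\text{for every }v\in\R^d .
\]
Let $F$ be $e^{\beta v_1}$ multiplied by a smooth compactly supported function of $p$ which equals $1$ on $[1,\bar p_2+1]$. Then $F$ is bounded on $\mathcal D$, and $[F]_0$ is finite and independent of $\lambda$. For $p\le\bar p_2$,
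\[
\LL_\lambda F=\lambda^2\Big(\beta^2D_{11}+\beta\sum_i\partial_{v_i}D_{i1}\Big)e^{\beta v_1}\gtrsim\lambda^2,
\]
provided $\beta$ is fixed large enough. The error in Proposition~\ref{prop:exp} is $O(\lambda^3)$. Hence there is $\lambda_0$ such that, for $\lambda\le\lambda_0$, the bounded sequence $\Phi'_n=\E[F_{n+L}|\G_n]$ satisfies
\[
\E[\Phi'_{n+1}-\Phi'_n\,|\,\G_n]\gtrsim\lambda^2\qquad\text{whenever }n\notin\mathcal E .
\]
The steps $n<N$ outside $\mathcal E$ form at most $\nu_T+1$ intervals, and the increments of $\Phi'$ telescope on each of them. Therefore
\[
\lambda^2\,\E\,\#\{n<N:\ n\notin\mathcal E\}\lesssim1+\E\,\nu_T=o(T).
\]
Together with~\eqref{eq:exc}, this proves~\eqref{eq:low2}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ADLP} B. Aguer, S. De Bi\`evre, P. Lafitte and P. E. Parris, Classical motion in force fields with short range correlations, \emph{J. Stat. Phys.} 138 (2010).
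\bibitem{BS} E. Bolthausen and A.-S. Sznitman, On the static and dynamic points of view for certain random walks in random environment, \emph{Methods Appl. Anal.} 9 (2002).
\bibitem{BR} C.-E. Br\'ehier and S. Rakotonirina-Ricquebourg, Asymptotic behavior of a class of multiple time scales stochastic kinetic equations, arXiv preprint (2021).
\bibitem{DV12} A. Debussche and J. Vovelle, Diffusion limit for a stochastic kinetic problem, \emph{Commun. Pure Appl. Anal.} 11 (2012).
\bibitem{DV21} A. Debussche and J. Vovelle, Diffusion-approximation in stochastically forced kinetic equations, \emph{Tunis. J. Math.} 3 (2021), arXiv:1707.07874.
\bibitem{DK} D. Dolgopyat and L. Koralov, Motion in a random force field, \emph{Nonlinearity} 22 (2009).
\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz, Asymptotic motion of a classical particle in a random potential in two dimensions: Landau model, \emph{Comm. Math. Phys.} 113 (1987).
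\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{GFZ} L. Golubovi\'c, S. Feng and F.-A. Zeng, Classical and quantum superdiffusion in a time-dependent random potential, \emph{Phys. Rev. Lett.} 67 (1991).
\bibitem{GR} T. Goudon and M. Rousset, Stochastic acceleration in an inhomogeneous time random force field, \emph{Appl. Math. Res. Express} (2009).
\bibitem{KP} H. Kesten and G. C. Papanicolaou, A limit theorem for stochastic acceleration, \emph{Comm. Math. Phys.} 78 (1980).
\bibitem{Kh} R. Z. Khasminskii, A limit theorem for the solutions of differential equations with random right-hand sides, \emph{Theory Probab. Appl.} 11 (1966).
\bibitem{KR} T. Komorowski and L. Ryzhik, Diffusion in a weakly random Hamiltonian flow, \emph{Comm. Math. Phys.} 263 (2006).
\bibitem{Ku} H. J. Kushner, \emph{Approximation and Weak Convergence Methods for Random Processes}, MIT Press, 1984.
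\bibitem{PSV} G. C. Papanicolaou, D. Stroock and S. R. S. Varadhan, Martingale approach to some limit theorems, \emph{Duke Turbulence Conference}, Duke Univ. Math. Ser. III, 1977.
\bibitem{PV} F. Poupaud and A. Vasseur, Classical and quantum transport in random media, \emph{J. Math. Pures Appl.} 82 (2003).
\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, third edition, Springer, 1999.
\bibitem{Ro} M. N. Rosenbluth, Comment on ``Classical and quantum superdiffusion in a time-dependent random potential'', \emph{Phys. Rev. Lett.} 69 (1992).
\bibitem{SD} E. Soret and S. De Bi\`evre, Stochastic acceleration in a random time-dependent potential, \emph{Stochastic Process. Appl.} 125 (2015).
\bibitem{St} P. A. Sturrock, Stochastic acceleration, \emph{Phys. Rev.} 141 (1966).
\end{thebibliography}

\end{document}
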